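# The final size of the random greedy independent set process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bennett and Bohman proved a lower bound for the random greedy independent set in a regular hypergraph with small codegrees, and suggested that it has the right order for a broad class of hypergraphs. We determine the final size, with polynomially small relative error, under their hypotheses and one stability condition. We also show that their hypotheses alone do not determine even the order of magnitude. The theorem gives the asymptotic number of edges, and every vertex degree, at the end of the $H$-free process for every strictly 2-balanced graph $H$. The leading constant was previously known only for the triangle. The theorem also covers hypergraph $H$-free processes, progression-free processes, and greedy arcs in projective planes.

## 1. Introduction

Let $\mathcal H$ be an $r$-uniform, $D$-regular hypergraph on a set $V$ of $N$ vertices. The *random greedy process* starts from the empty set and repeatedly adds a vertex, chosen uniformly among those whose addition creates no edge. It ends with a maximal independent set $I$. Throughout, $r\ge3$ is fixed, $N\to\infty$, and
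$$k=r-1,\qquad L=D^{1/k}.$$
Let $\Delta_j$ be the largest number of edges containing a given $j$-set. Let $\Gamma$ be the maximum, over $v\ne v'$, of the number of $k$-sets $S$ for which $S\cup\{v\}$ and $S\cup\{v'\}$ are both edges. Bennett and Bohman [1] assume that, for a fixed $\epsilon>0$,
$$D>N^\epsilon,\qquad \Delta_j<L^{r-j}D^{-\epsilon}\quad(2\le j\le k),\qquad \Gamma<D^{1-\epsilon}.\tag{1}$$
They prove that $|I|=\Omega(N(\log N/D)^{1/k})$ with high probability, and suggest that this order is correct for a broad class of hypergraphs.

### Previous results

The main example is the $H$-free process, in which $V=E(K_n)$ and the edges of $\mathcal H$ are the copies of $H$.

- For strictly 2-balanced graphs, Bohman and Keevash [3] proved the lower bound and conjectured a matching upper bound on the maximum degree. This was proved for $K_3$ [2], for $K_4$ [7, 8], for cycles [7, 9], and for all such graphs in a recent preprint of He [6]. These results hold up to constant factors.
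- The leading constant was known only for $K_3$. Fiz Pontiveros, Griffiths and Morris [5] and Bohman and Keevash [4] showed that the process ends with $(\frac1{2\sqrt2}+o(1))n^{3/2}\sqrt{\log n}$ edges.
- For a general class of hypergraphs $H$, Kühn, Osthus and Taylor [10] obtained upper bounds within logarithmic factors.
- Schillewaert and Verstraëte [11] used a different construction to show that, under (1), a maximal independent set of size $(1+o(1))N(\log L)^{1/k}/L$ *exists*. They record the upper bound for the greedy process as a problem left open in [1].

### New results

Let $A$ be the symmetric stochastic matrix with $A_{vv}=0$ and $A_{uv}=|\{e\in\mathcal H:u,v\in e\}|/(kD)$ for $u\ne v$. Call the sequence of hypergraphs *stable* if
$$\sup_{0\le s\le\log D}\|\exp(-sA)\|_{\infty\to\infty}=N^{o(1)}.\tag{2}$$
This holds whenever all eigenvalues of $A$ are within $o(1)$ of a subset of $[0,1]$ of bounded size (Lemma 16). Define $x$ by
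$$\int_0^x\exp(s^k)\,ds=L,\qquad\text{so that}\qquad x^k=\log L+\tfrac{k-1}{k}\log\log L+\log k+o(1).\tag{3}$$
We write *w.o.p.* for "with probability $1-N^{-\omega(1)}$".

**Theorem 1.** *For all $r\ge3$ and $\epsilon,\gamma>0$ there is $c>0$ with the following property. If $\mathcal H$ satisfies (1) and (2), and $U\subseteq V$ has $|U|\ge LN^\gamma$, then w.o.p.*
$$|I\cap U|=(1\pm N^{-c})\,\frac{x|U|}{L}.$$
*In particular, w.o.p. $|I|=(1+o(1))N\left(\frac{\log D}{(r-1)D}\right)^{1/(r-1)}$.*

The choice $U=V$ is allowed, because $kD\le N\Delta_2$ gives $N\ge LD^\epsilon$.

A $j$-uniform hypergraph $H$ with $e_H\ge3$ is *strictly $j$-balanced* if $\frac{e_F-1}{v_F-j}<\frac{e_H-1}{v_H-j}$ for every proper subhypergraph $F$ with at least two edges.

**Corollary 2.** *Let $H$ be strictly $j$-balanced with minimum degree at least 2 (which is automatic for graphs). Put $k=e_H-1$ and $D=j!\,e_H(n-j)_{v_H-j}/\operatorname{aut}(H)$. For some $c>0$, w.o.p. every vertex has degree $(1\pm n^{-c})\binom{n-1}{j-1}x/L$ at the end of the $H$-free process on $n$ vertices. Hence the final number of edges is*
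$$(1+o(1))\binom nj\left(\frac{(v_H-j)\operatorname{aut}(H)}{j!\,e_H(e_H-1)}\cdot\frac{\log n}{n^{v_H-j}}\right)^{1/(e_H-1)}.$$

For example, the $K_4$-free process ends with $(\frac12(\frac45)^{1/5}+o(1))n^{8/5}(\log n)^{1/5}$ edges. The precision is new even for triangles, where the final number of edges is
$$\frac{n^{3/2}}{2\sqrt2}\sqrt{\log n+\log\log n+\log2+o(1)}.$$

**Corollary 3.** *The following hold w.o.p.*

*(a) For prime $N$, the random greedy subset of $\mathbb Z_N$ with no $r$-term progression has size $(1+o(1))\left(\frac{2N^{r-2}\log N}{r(r-1)}\right)^{1/(r-1)}$.*

*(b) In any projective plane of order $q$, the random greedy complete arc has size $\sqrt{q(3\log q+\log\log q+\log3+o(1))}$.*

Part (b) confirms, for greedy arcs, Fisher's prediction $\sqrt{3q\log q}$ (see [14, 15]). For large $q$ it also proves the conjectured upper bound $\sqrt{q(3\log q+\log\log q+\log 3)}+\sqrt{q/(3\log q)}+3$ for the smallest complete arc, recorded in [15].

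Finally, hypothesis (2) cannot be dropped.

**Theorem 4.** *There are $\epsilon>0$ and a sequence of regular 3-uniform hypergraphs satisfying (1) for which $|I|\ge N^\epsilon\cdot N(\log N/D)^{1/2}$ with probability bounded away from zero.*

### Method

The proof has two phases. The first runs until each available vertex conflicts with only about $N^\delta$ others. We track the rates at which vertices become unavailable. Their errors satisfy a linear integral equation with a random kernel. A matrix martingale argument shows that this kernel is spectrally close to a multiple of $A$, and (2) then controls the errors. This replaces the large families of self-correcting variables used for triangles in [4, 5].

In the second phase we freeze the process, unfold it into a tree, and bound collisions in a backward exploration. This scheme comes from the work of Keevash [12] and OpenAI [13] on removal processes. A stability hypothesis like (2), interpolation from $L^2$ to $L^p$, and a partite obstruction also appear in [12]. Exploration in order of priority goes back to [16]. Here a vertex is blocked by several others jointly, and we test these vertices in synchronised rounds to keep the exploration small.

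## 2. Set-up and crude bounds

We write $\xi\lesssim\xi'$ for $\xi\le N^{o(1)}\xi'$, uniformly over the vertices, times and states considered. The symbol $O^*(\xi)$ denotes a quantity of absolute value $\lesssim\xi$. For vertex weights $\mu_w$, put $\mu(F)=\prod_{w\in F}\mu_w$. Unlabelled matrix norms are spectral norms.

We use Freedman's inequality in continuous time [17, Lemma 2.1]. If a martingale $M$ starts at 0, has jumps of size at most $b$, and has predictable quadratic variation at most $\sigma^2$, then $\mathbb P(\sup|M|\ge y)\le2\exp\big(-y^2/(2\sigma^2+2by)\big)$.

Fix $\delta>0$ so small that $d=N^\delta$ satisfies $d^C\le\min(D^\epsilon,N^\gamma)$, where $C$ is a sufficiently large constant depending only on $r$. Since $\Delta_k\ge1$, we have $D^\epsilon\le L\le N$. Put
$$\eta=d^{-1/4},\qquad \ell(t)=L\exp(-t^k),\qquad\lambda(t)=kt^{k-1},\qquad \bar A=LA.$$
The entries of $\bar A$ are at most $D^{-\epsilon}$. Define $t_0$ by $\ell(t_0)=d$, and let $\mathcal T=\{t_0+1,\dots,t_0+k\}$.

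For $0\le t\le t_0$, let $I_t$ be the current independent set. Let $V_t$ be the set of *open* vertices, those outside $I_t$ that can be added. Each open vertex *fires* at rate $1/\ell(t)$ and then joins $I_t$. This is the greedy process in continuous time.

Two distinct open vertices are *adjacent* if some edge, a *witness*, contains both and has its other vertices in $I_t$. For open $y$, let $R_y$ consist of $y$ and its neighbours. These are the vertices that leave $V_t$ when $y$ fires. Define
$$h_v=\frac{|R_v|}{\ell}-\lambda,\qquad a_v=\frac{\mathbf 1[v\in V_t]}{\ell},\qquad z_v^T=\mathbf 1[v\in I_t]+(T-t)a_v,$$
with $h_v=0$ for $v\notin V_t$. We also write $a(t)$ for the diagonal matrix with entries $a_v(t)$.

Let $\nabla_yf$ be the change in $f$ when $y$ fires. The drift of $f$ is $\mathcal Lf=\partial_tf+\ell^{-1}\sum_{y\in V_t}\nabla_yf$.

**Products.** Let $t<T$, and let $f$ be a product with one factor, $a_w$ or $z_w^T$, for each $w$ in a set $F$. Let $J=F\cap V_t$, and let $J'\subseteq J$ consist of the vertices with a factor $z_w^T$. Then $\partial_tf=f\cdot(\lambda|J|-|J'|/(T-t))$.

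Only firings in $\bigcup_{w\in J}R_w$ change $f$. Such a firing sets $f$ to zero, unless the vertex lies in $J'$ and has no neighbour in $J$. In that case it multiplies $f$ by $\ell/(T-t)$. Therefore
$$\mathcal Lf=f\cdot\left(-\sum_{w\in J}h_w+\frac{\sum_{w\in J}|R_w|-|\bigcup_{w\in J}R_w|}{\ell}-\frac{b}{T-t}\right),\tag{4}$$
where $b$ is the number of vertices of $J'$ with a neighbour in $J$.

**Tangled edges.** Let $v,y\in V$, possibly equal. An edge $e\ni v$ is *$(v,y)$-tangled* at time $t$ if $y\in e-v$, or if some edge $e'\ne e$ meets $e-v$, has at least two vertices in $e\cup\{y\}$, and has its other vertices in $I_t$. A witness has exactly two open vertices. Hence $e$ is $(v,y)$-tangled in both of the following cases.

- **(T1)** $y$ is open, $R_y$ meets $e-v$, and either $y\ne v$ or $e$ has at least three open vertices.
- **(T2)** $v$ is open and $e-v$ contains two adjacent vertices.

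**The stopping time.** Define the nondecreasing weights
$$\beta_w(t)=\sup_{s\le t}a_w(s)=\frac1L+\int_0^t\lambda a_w\,ds,\qquad\mu_w(t)=\mathbf 1[w\in I_t]+\beta_w(t).$$
Then $\beta_w\le1/d$, $\mu_w\le2$, and $z_w^T\lesssim\mu_w$ for $T\in\mathcal T$. Let $\Lambda=(\log N)^{C_0}$, with $C_0=C_0(r)$ large. The *crude bounds* are the following, for all $v,y\in V$ and $v'\ne v$:
$$\sum_{e\ni v}\mu(e-v)\le\Lambda,\qquad\sum_{e\ni v,v'}\mu(e-v-v')\le\Lambda,\qquad\sum_u\bar A_{vu}\beta_u\le\Lambda,\tag{5}$$
$$\sum_{e\ (v,y)\text{-tangled}}\ \sum_{u\in e-v}\beta_u\,\mu(e\setminus\{u,v,y\})\le\Lambda/d.\tag{6}$$
Let $\tau$ be the infimum of the times at which a crude bound fails or $\|h\|_\infty>\eta$, capped at $t_0$.

Before $\tau$, distinct open vertices $v,y$ satisfy
$$|R_v\cap R_y|/\ell\le(\Lambda+1)/d.\tag{7}$$
Indeed, for each $u\in(R_v\cap R_y)-v$, a witness for $u,v$ is tangled by (T1) and contributes at least $1/\ell$ to (6). Also, for a product $f$ as above with $|F|\le k$ and $T\in\mathcal T$, the description of its jumps gives, before $\tau$,
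$$\ell^{-1}\sum_y|\nabla_yf|\lesssim f.\tag{8}$$

The next lemma is an upper-bound variant of [1, Lemma 5.1], which follows an idea of Wolfovitz.

**Lemma 5.** *Let $S,F$ be disjoint with $|S|+|F|\le\log^4N$, and let $t_w\in[0,t_0]$ for $w\in S$. Then*
$$\mathbb P\big(F\subseteq I_\tau,\text{ and }t_w\le\tau,\ w\in V_{t_w}\text{ for all }w\in S\big)\le2\Big(\frac{t_0}L\Big)^{|F|}\prod_{w\in S}\frac{\ell(t_w)}L.$$

*Proof.* Let $f(t)=\prod_{w\in F}z_w^{t_0}(t)\prod_{w\in S}a_w(t\wedge t_w)$. By (4) and (7), before $\tau$ we have $\mathcal Lf\le N^{o(1)}\eta f=o(1/t_0)f$. So $\mathbb Ef(\tau)\le2f(0)=2(t_0/L)^{|F|}L^{-|S|}$. On the stated event, $f(\tau)=\prod_{w\in S}\ell(t_w)^{-1}$. ∎

Expand the definition of $\mu_w$ and use $t_0+1+t_0^k\le2\log N$. Lemma 5 then gives
$$\mathbb E\prod_{w\in S}\mu_w(\tau)\le2\Big(\frac{2\log N}L\Big)^{|S|}\qquad(|S|\le\log^4N).\tag{9}$$

For $v\in Z\subseteq V$, call an edge $e$ *clean over $(Z,v)$* if $e\cap Z=\{v\}$ and no other edge contained in $Z\cup e$ meets $e-v$.

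**Lemma 6.** *At most $O(|Z|^rD^{1-\epsilon})$ edges with $e\cap Z=\{v\}$ are not clean.*

*Proof.* Let $e'\ne e$ lie in $Z\cup e$ and have $b\ge1$ vertices in $e-v$. The case $b=k$ gives at most $|Z|\Gamma$ choices. If $b<k$, choose $e'$ and then $e$. This gives at most $|Z|^r\Delta_{r-b}\Delta_{b+1}\le|Z|^rD^{1-2\epsilon}$ choices. ∎

**Lemma 7.** *W.o.p. the crude bounds hold at time $\tau$ with $\Lambda/2$ in place of $\Lambda$.*

*Proof.* We bound the $m$th moment of each sum, where $m=\lceil\log^2N\rceil$. In (6), first bound the indicator that $e$ is tangled by
$$\mathbf 1[y\in e-v]+\sum_{e'}\mu\big(e'\setminus(e\cup\{y\})\big).$$
Here $e'\ne e$ runs over edges that meet $e-v$ and have at least two vertices in $e\cup\{y\}$.

Expand the $m$th power and go through the $m$ factors of each term in order. Call a vertex *old* if it is one of the fixed vertices $v,v',y$ or has already occurred. Use $\mu_w\le2$ and $\beta_w\le1/d$ for old vertices, and $\beta_w\le\mu_w$ for new ones. By (9), taking expectations assigns the *price* $2\log N/L$ to each new vertex. So the moment is at most $2\Pi^m$, where $\Pi$ is the largest total price of one factor, given a set $Z$ of $O(m)$ old vertices.

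We estimate $\Pi$ up to factors $(\log N)^{O_r(1)}$. By (1), the edges with exactly $j$ old vertices have total price at most $1$ if $j\in\{1,r\}$, and at most $D^{-\epsilon}$ if $2\le j\le k$. This handles the first two sums in (5). The third has price at most $2\log N+|Z|$.

For (6), the total price of the edges $e'$, given $e$, is at most $1$. There are three cases for $e$.

- If $e$ meets $Z-v$, its total price is at most $D^{-\epsilon}+1/d$. When $e\subseteq Z$, the saving comes from $\beta_u$. This case includes $y\in e-v$.
- If $e\cap Z=\{v\}$ and $e$ is not clean, Lemma 6 gives total price at most $D^{-\epsilon}$.
- If $e$ is clean, then $e'$ has between $2$ and $k$ vertices in $Z\cup e$, so the total price of $e'$ is at most $D^{-\epsilon}$.

By Markov's inequality, a sum exceeds $2\Pi$ with probability at most $2^{1-m}$. A union bound finishes the proof. ∎

## 3. An integral equation for the errors

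Define
$$X_v^T(t)=\partial_T\sum_{e\ni v}z^T(e-v)=\sum_{e\ni v}\sum_{u\in e-v}a_u\,z^T(e-u-v).$$
This is a prediction, made at time $t$, of $|R_v|/\ell$ at time $T$. Initially $X_v^T(0)=\lambda(T)$. Define symmetric matrices with zero diagonal by
$$B_{vu}(T,t)=\sum_{e\ni u,v}z^T(e-u-v),\qquad K(T,t)=\partial_T\big[(T-t)B(T,t)\big].$$
Then $K_{vu}=\partial X_v^T/\partial a_u$ and $B(T,0)=\lambda(T)\bar A$.

All of $X,B,K,\lambda$ are polynomials in $T$ of degree at most $k-1$. For $0\le T\le\log N$, the value and derivative of such a polynomial are linear combinations of its values on $\mathcal T$, with coefficients $O^*(1)$. We refer to this as *interpolation in $T$*.

**Lemma 8.** *W.o.p., for all $s\le\tau$, $v\in V_s$ and $0\le T\le\log N$,*
$$X_v^T(s)=\lambda(T)-\int_0^s\big(K(T,t)a(t)h(t)\big)_v\,dt+O^*(d^{-1/2}).\tag{10}$$
*Consequently, for all $T\le\tau$ and $v\in V_T$,*
$$h_v(T)=-\int_0^T\big(K(T,t)a(t)h(t)\big)_v\,dt+O^*(d^{-1/2}).\tag{11}$$

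*Proof.* By interpolation it suffices to prove (10) for $T\in\mathcal T$. Suppose that $t<\tau$ and $v$ is open. By (5), $X_v^T\lesssim1$.

Apply (4) to each summand of $X_v^T$. The first terms sum to $-(Kah)_v$. The second terms sum to $O^*(1/d)$ by (7), and so do the third terms by (T2) and (6). The firing of $v$ itself contributes at most $X_v^T/\ell\lesssim1/d$ in absolute value to the drift.

For $y\ne v$, (T1) and (6) give $|\nabla_yX_v^T|\lesssim1/d$. Consider the compensated sum of these jumps, stopped at $\tau$ or when $v$ stops being open. By (8), its predictable quadratic variation is $\lesssim1/d$. Freedman's inequality and a union bound give (10).

Finally, $\ell(T)X_v^T(T)$ counts the witnesses containing $v$. If a neighbour of $v$ has several witnesses, all of them are $(v,v)$-tangled. So Lemma 7 gives $X_v^T(T)=|R_v|/\ell+O^*(1/d)$, and (11) follows. ∎

## 4. The kernel is spectrally close to its initial value

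We need to control a symmetric matrix whose entries change while some of its rows and columns are deleted.

**Lemma 9.** *Let $M$ be a real symmetric $n\times n$ matrix with $\|M\|\le2^J\rho$, where $J\ge0$ is an integer and $\rho>0$. Let $0<\varepsilon<1$. Suppose that numbers $\nu_y\ge0$, orthogonal projections $P_y$ and symmetric matrices $Y_y$ satisfy*
$$\|P_yM\|,\ \|Y_y\|\le\varepsilon\rho,\qquad\Big\|\sum_y\nu_yP_y\Big\|\le b,\qquad\Big\|\sum_y\nu_yY_y^2\Big\|\le b\varepsilon^2\rho^2.$$
*For an integer $m\ge2$, put $\Phi(M)=\operatorname{tr}M^{2m}+n\rho^{2m}$ and $M_y=(1-P_y)(M+Y_y)(1-P_y)$. Then*
$$\sum_y\nu_y\left|\Phi(M_y)-\Phi(M)-2m\operatorname{tr}\big(M^{2m-1}Y_y-M^{2m}P_y\big)\right|\le C_m(J+1)^{4m}b\,\varepsilon\,\Phi(M).$$

*Proof.* Drop the subscript $y$. Expand $\operatorname{tr}[((M+Y)(1-P))^{2m}]$ into cyclic words. Each word has $2m$ letters from $\{M,Y\}$ and no two consecutive letters $P$. Call $P$ and $Y$ *special*. The words with at most one special letter give exactly the subtracted terms.

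Let $Q_0$ be the spectral projection of $|M|$ onto $[0,\rho]$, and let $Q_i$ be the one onto $(2^{i-1}\rho,2^i\rho]$. In a remaining word, each gap between consecutive special letters is a power of $M$, possibly the zeroth. Insert $1=\sum_{i=0}^JQ_i$ in every gap. This gives at most $(J+1)^{4m}$ terms.

In one such term, let $i$ be the largest index used and put $\theta=2^i\rho$. Write the term as $\operatorname{tr}(SM^jQ_iS'W)$, with $S,S'$ special. Its absolute value is at most
$$\theta^j\|SQ_i\|_{\rm HS}\|S'Q_i\|_{\rm HS}\|W\|.$$
Each letter $M$ contributes at most $\theta$, and each $Y$ in $W$ contributes at most $\varepsilon\rho$. If the word has no $Y$, then $S'=P$ and $W$ begins with $M$. We may then replace $W$ by $PW$ and use $\|PM\|\le\varepsilon\rho$.

Put $\hat P=P$ and $\hat Y=Y/(\varepsilon\rho)$. In all cases the term is at most $\varepsilon\theta^{2m}\|\hat SQ_i\|_{\rm HS}\|\hat S'Q_i\|_{\rm HS}$ in absolute value. The hypotheses give $\sum_y\nu_y\|\hat S_yQ_i\|_{\rm HS}^2\le b\operatorname{tr}Q_i$. Now apply Cauchy–Schwarz and $\theta^{2m}\operatorname{tr}Q_i\le4^m\Phi(M)$. ∎

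We apply this to the following symmetric matrices, all of which vanish at $t=0$:
$$E_T(t)=B(T,t)-\lambda(T)\bar A\quad(T\in\mathcal T),\qquad E_*(t)=\bar A\big(a(t)-a(0)\big)\bar A.$$
The *mass* of row $v$ of a matrix $E$ is $\sum_u|E_{vu}|\beta_u$. We use the Schur test: for nonnegative diagonal matrices $a,a'$,
$$\|a^{1/2}Ea'^{1/2}\|^2\le\Big(\max_v\sum_u|E_{vu}|a'_u\Big)\Big(\max_u\sum_v|E_{vu}|a_v\Big).\tag{12}$$

**Lemma 10.** *W.o.p.*
$$\|a(s_1)^{1/2}E(s_2)a(s_3)^{1/2}\|\le d^{-1/10}\tag{13}$$
*holds for $E=E_*$ and all $s_1,s_2,s_3\le\tau$. It also holds for each $E=E_T$ and all such times with $s_2\le\min(s_1,s_3)$.*

*Proof.* First fix deterministic $s_1,s_2,s_3\in[0,t_0]$, and put
$$G(s)=a(s\wedge s_1)^{1/2}E(s\wedge s_2)a(s\wedge s_3)^{1/2},\qquad M(s)=\begin{pmatrix}0&G\\G^{\mathsf T}&0\end{pmatrix}.$$
Write $[E']$ for the matrix built like $M$, with $E'$ in place of $E$. An index in the first copy of $V$ is *active* if it is open and $s<s_1$. An index in the second copy is active if it is open and $s<s_3$.

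When $y$ fires, $M$ becomes $(1-P_y)(M+Y_y)(1-P_y)$. Here $P_y$ projects onto the active indices in $R_y$, and $Y_y=[\nabla_yE]$. After time $s_2$ we read $\nabla_yE$ and $\mathcal LE$ as zero. For $E=E_T$ and $s<s_2$, both weight matrices are supported on $V_s$, so in this case we restrict $\nabla_yE$ and $\mathcal LE$ to $V_s\times V_s$.

The following estimates hold for $s<\tau$. They apply to frozen factors too, since $\beta$ and $\mu$ are nondecreasing.

1. *The entries and row masses of $E$ are $O^*(1)$.* This follows from (5) and the entrywise bound $|E_*|\le\bar A\beta\bar A$. The entries of $E_*$ are even $O^*(D^{-\epsilon})$.

2. *For open $y$ and any $v\ne y$, we have $\sum_{u\in R_y}|E_{vu}|\beta_u\lesssim1/d$.* For $B$, use (T1) and (6). For $\bar A$ and $E_*$, use their small entries and $\sum_{u\in R_y}\beta_u=\lambda+h_y$.

3. *The row masses of $\nabla_yE$ are $\lesssim1/d$, and those of $\ell^{-1}\sum_y|\nabla_yE|$ are $\lesssim1$.* Absolute values here are entrywise. For $E_T$, an edge contributing to $\nabla_yB_{vu}$ has at least three open vertices, so (T1) and (6) give the first claim. The second follows from (8) and (5). For $E_*$, use $\nabla_yE_*=-\bar A\,a\mathbf 1_{R_y}\bar A$ and (5).

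4. *The row masses of $\mathcal LE$ are $\lesssim\eta$.* For $E_T$, use (4)–(7) and (T2). For $E_*$, use $\mathcal LE_*=-\bar A\operatorname{diag}(a_vh_v)\bar A$.

Restrict $G$ to the columns in $R_y$. Without row $y$, its norm is $\lesssim d^{-1/2}$, by estimates 1 and 2 and (12). Row $y$ has squared length at most $\beta_y\sum_uE_{yu}^2\beta_u\lesssim1/d$. The same holds for $G^{\mathsf T}$. Using also estimates 3 and 4 with (12), we obtain
$$\|P_yM\|\lesssim d^{-1/2},\qquad\|Y_y\|\lesssim d^{-1},\qquad\Big\|\ell^{-1}\sum_yY_y^2\Big\|\lesssim d^{-1},\qquad\|[\mathcal LE]\|\lesssim\eta.$$
Moreover $\|M\|\lesssim1$, and $\ell^{-1}\sum_yP_y$ is diagonal, with entry $\lambda+h_v$ at each active index $v$ and zero elsewhere.

Apply Lemma 9 with $\rho=\varepsilon=d^{-1/8}$, $\nu_y=1/\ell$, $b=\lambda+1$, $J=O(\log N)$ and fixed $m$. Between firings the active weights grow at rate $\lambda$, which cancels the main part of the deletion term. Hence
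$$\mathcal L\Phi=2m\operatorname{tr}\big(M^{2m-1}[\mathcal LE]\big)-2m\sum_{v\text{ active}}h_v(M^{2m})_{vv}+O^*(\varepsilon\Phi)=O^*(\varepsilon\Phi).$$
The last step uses $\operatorname{tr}|M|^{2m-1}\le\Phi/\rho$ and $\eta=\varepsilon\rho$.

Thus $\exp(-s/t_0)\Phi(M(s))$, stopped at $\tau$, is a supermartingale with initial value $2N\rho^{2m}$. By the maximal inequality,
$$\mathbb P\Big(\sup_{s\le\tau}\|M(s)\|\ge\tfrac12d^{-1/10}\Big)=O_m(Nd^{-m/20}).$$
Since $m$ is arbitrary, this probability is $N^{-\omega(1)}$, uniformly in $s_1,s_2,s_3$.

To pass to all times, take a union bound over a grid of mesh $N^{-C'}$, where $C'$ is any large constant. With probability $1-O(N^{3-C'})$, no grid cell contains two firings. Round a time up if it is at or after a firing in its cell, and down otherwise, capping the result at $\tau$. This preserves the state and the order of the times, and changes the matrix in (13) by $N^{O(1)-C'}$. As $C'$ is arbitrary, the lemma follows. ∎

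## 5. Stability and the end of the first phase

The next lemma serves both phases. It is the only place where (2) is used.

**Lemma 11.** *Assume the conclusions of Lemmas 7 and 10. Consider either of the following settings.*

*(a) $[t_-,t_+]=[0,\tau]$ and $\mathcal K(T,t)=K(T,t)$.*

*(b) $\tau=t_-=t_0\le t_+\le(\log D)^{1/k}$ and $\mathcal K(T,t)=B(T,t_0)$. All state variables, including $a$ and $V_t$, are frozen after $t_0$.*

*Let $g(t)$ be a bounded measurable family of vectors, with $g(t)$ supported on $V_t$. Suppose that*
$$\Big|g_v(T)+\int_{t_-}^T\big(\mathcal K(T,t)a(t)g(t)\big)_v\,dt\Big|\le\xi\qquad(T\in[t_-,t_+],\ v\in V_T).$$
*Then $\sup_t\|g(t)\|_\infty\lesssim\xi$.*

*Proof.* Fix $p\ge2$ and write $\|f\|_{(s)}=(\sum_va_v(s)|f_v|^p)^{1/p}$. This is within a factor $N^{1/p}$ of $\max_{v\in V_s}|f_v|$.

Consider a map $f\mapsto Ea(t)f$, from weights $a(t)$ to weights $a(s)$. Its $2\to2$ norm is $\|a(s)^{1/2}Ea(t)^{1/2}\|$. Its $\infty\to\infty$ norm is at most the largest row mass of $E$. By Riesz–Thorin, its $p\to p$ norm is $\lesssim1$ for $E=\bar A$, and $\lesssim\zeta:=d^{-1/(5p)}$ for the matrices in (13). Put
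$$m_g=\sup_t\|g(t)\|_{(t)},\qquad\Theta=\zeta m_g+N^{1/p}\xi.$$

Let $\kappa(T,t)=\partial_T[(T-t)\lambda(T)]$ in case (a), and $\kappa(T,t)=\lambda(T)$ in case (b). By interpolation in $T$, the matrix $\mathcal K-\kappa\bar A$ is a combination of the $E_{T'}(t)$, $T'\in\mathcal T$, with coefficients $O^*(1)$. Set
$$f(t)=\bar Aa(t)g(t),\qquad F(T)=\int_{t_-}^T\kappa(T,t)f(t)\,dt.$$
The hypothesis gives $\|g(T)+F(T)\|_{(T)}\lesssim\Theta$.

Apply $\bar Aa(T)$ to $g(T)+F(T)$. Since $\bar Aa(0)=A$, we have $\bar Aa(T)f(t)=Af(t)+E_*(T)a(t)g(t)$. Therefore
$$f=-AF+\psi,\qquad\text{where }\|\psi(T)\|_{(s)}\lesssim\Theta\text{ for all }s\in[0,t_+].$$

In case (a), let $y(T)=\int_0^T(T-t)f(t)\,dt$. Then $F=(\lambda y)'$ and $y'=-\lambda Ay+\int_0^T\psi$. In case (b), let $y(T)=\int_{t_0}^Tf$. Then $F=\lambda y$ and $y'=-\lambda Ay+\psi$.

Both equations have zero initial value and propagator $\exp(-(T^k-t^k)A)$. By (2), symmetry and Riesz–Thorin, the propagator has norm $\lesssim1$ with respect to $\|\cdot\|_{(0)}$. So $\|F(T)\|_{(0)}\lesssim\Theta$ in both cases.

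Now $f=-\bar Aa(0)F+\psi$ gives $\|f(t)\|_{(s)}\lesssim\Theta$ for all $s,t$. Hence $\|F(T)\|_{(T)}\lesssim\Theta$, and so $m_g\lesssim\Theta$. Since $\zeta$ is a fixed negative power of $N$, this gives $m_g\lesssim N^{1/p}\xi$. Thus $\|g(t)\|_\infty\lesssim N^{2/p}\xi$, and $p$ is arbitrary. ∎

**Proposition 12.** *W.o.p. $\tau=t_0$, and*
$$|U\cap V_{t_0}|=(1+O^*(\eta))\frac{d|U|}L,\qquad|U\cap I_{t_0}|=(1+O^*(\eta))\frac{t_0|U|}L.\tag{14}$$
*Moreover $X_v^T(t_0)=\lambda(T)+O^*(\eta)$ for all $v\in V_{t_0}$ and $0\le T\le\log N$.*

*Proof.* By (11) and Lemma 11(a), $\|h(t)\|_\infty\lesssim d^{-1/2}$ for all $t\le\tau$. Together with Lemma 7, this shows that every bound defining $\tau$ holds strictly at $\tau$. By right-continuity, $\tau=t_0$. The estimate for $X_v^T$ follows from (10), because $K$ has row masses $\lesssim1$.

For $T\in\mathcal T$, let $Z=\sum_{u\in U}z_u^T$. Then $Z(0)=T|U|/L\ge N^\gamma$. Before $\tau$ we have $|\mathcal LZ|\le\eta Z$ and $|\nabla_yZ|\lesssim1$. If we also stop when $Z$ exceeds $2Z(0)$, its predictable quadratic variation is $\lesssim Z(0)$ by (8). Freedman's inequality gives $Z(t_0)=(1+O^*(\eta))Z(0)$ w.o.p. Using two values of $T$ gives (14). ∎

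## 6. The second phase

Let $\mathcal G$ be the event that the conclusions of Lemmas 7 and 10 and Proposition 12 hold. Except in Lemma 15, we condition on a first-phase history in $\mathcal G$.

Let $\mathcal R$ be the set of edges of $\mathcal H$ contained in $V_{t_0}\cup I_{t_0}$. For $e\in\mathcal R$, put $e^\circ=e\cap V_{t_0}$ and $j(e)=|e^\circ|-1$. Then $1\le j(e)\le k$.

Put $\phi(T)=\exp(T^k-t_0^k)$ and define $t_1$ by $\int_{t_0}^{t_1}\phi=d$. Equivalently, $\int_{t_0}^{t_1}\exp(s^k)\,ds=L$. Since $\int_0^{t_0}\exp(s^k)\,ds\le t_0L/d$, comparison with (3) gives
$$t_1=x+O^*(1/d),\qquad t_1^k-t_0^k=(1+o(1))\log d,\qquad t_1-t_0\ge1.$$
Let $\pi=(t_1-t_0)/d$. Integrating the estimate for $X_v^T(t_0)$ over $T$ gives
$$\sum_{e\in\mathcal R:\,v\in e}\Big(\frac{T-t_0}d\Big)^{j(e)}=T^k-t_0^k+O^*(\eta)\qquad(v\in V_{t_0},\ t_0\le T\le t_1).\tag{15}$$

Give the open vertices independent *clocks* with density $\phi/d$ on $[t_0,t_1]$. Offer them in increasing order, accepting each when possible. This completes the greedy process with the correct law.

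### 6.1 The tree model

For $v\in V_{t_0}$, define a rooted tree $\mathbb T_v$ whose nodes are labelled by open vertices. The root has label $v$. A node with label $u$ has one *group* of children for each $e\in\mathcal R$ containing $u$, except the edge through which the node was reached. This group has one child for each label in $e^\circ-u$.

Suppose the nodes carry clocks $c(\cdot)$, and let $c(G)$ be the largest clock in a group $G$. A group is *successful* if each member is free at its own clock time. A node is *free at time $T$* if it has no successful group with $c(G)<T$.

This recursion follows strictly decreasing clocks. It is therefore well defined when the clocks take finitely many values. It is also almost surely well defined for independent clocks: the tree has bounded degrees, and $m$ given clocks are decreasing with probability $1/m!$.

If every node is given the true clock of its label, then *the root is free at its own clock time exactly when $v\in I$*. Indeed, the same statement holds for every node whose parent, if there is one, has a larger clock. This follows by induction on the clock value, since the omitted parent edge cannot block such a node.

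Now give the nodes independent clocks of density $\phi/d$. Let $Q_v(T)$ be the probability that the root of $\mathbb T_v$ is free at time $T$. Let $Q_{v,e}(T)$ be the same probability for a node with label $v$ reached through $e$. By independence,
$$Q_v(T)=\prod_{e\in\mathcal R:\,v\in e}\Big(1-\prod_{u\in e^\circ-v}p_{u,e}(T)\Big),\qquad p_{u,e}(T)=\frac1d\int_{t_0}^T\phi\,Q_{u,e}.\tag{16}$$
The function $Q_{v,e}$ is the same product without the factor for $e$.

**Lemma 13.** *We have $Q_v(T)=(1+O^*(\eta))/\phi(T)$ on $[t_0,t_1]$. The same holds if one or two factors are omitted in (16). In particular, the root is free at its own clock time with probability $(1+O^*(\eta))\pi$.*

*Proof.* Put $g_v=\phi Q_v-1$. Let $[t_0,t_+]\subseteq[t_0,t_1]$ be the largest interval on which all $|g_v|\le\eta^{1/2}$ and all $\phi Q_{v,e}\le2$. On this interval $p_{u,e}\lesssim1/d$, so every factor in (16) is $1-O^*(1/d)$. Hence
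$$p_{u,e}(T)=\frac{T-t_0}d\big(1+\bar g_u+O^*(1/d)\big),$$
where $\bar g_u$ is the mean of $g_u$ on $[t_0,T]$. Taking logarithms in (16),
$$-\log Q_v(T)=\sum_{e\in\mathcal R:\,v\in e}\Big(\frac{T-t_0}d\Big)^{j(e)}\Big(1+\sum_{u\in e^\circ-v}\bar g_u+O^*(\eta)\Big).$$
By (15) and $\log(1+g_v)=g_v+O(\eta)$, this becomes
$$g_v(T)=-\int_{t_0}^T\big(B(T,t_0)a(t_0)g(t)\big)_v\,dt+O^*(\eta).$$
Lemma 11(b) gives $|g_v|\lesssim\eta$. By continuity, $t_+=t_1$. ∎

### 6.2 A small exploration

Define $T_i\ge t_0$ by $\phi(T_i)=2^i$. The following procedure decides whether a node $\mathsf v$ is free at time $T$. All unspecified orders and ties follow a fixed rule.

> **Test$(\mathsf v,T)$.** Read the clocks of all children of $\mathsf v$. Treat the groups $G$ with $c(G)<T$ in increasing order of $c(G)$.
>
> To treat $G$, perform rounds $i=1,\dots,\lceil\log_2\phi(t_1)\rceil$. In round $i$, call Test$(\mathsf u,\min(c(\mathsf u),T_i))$ for each $\mathsf u\in G$. Abandon $G$ at the first answer "not free".
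>
> If a group survives all rounds, stop and answer "not free". If all groups are abandoned, answer "free".

The procedure is correct because a node that is free at some time is free at all earlier times. The *run from $v$* reads the root's clock and tests the root at that time.

Give a group with edge $e$ the weight $W(e)=\pi^{j(e)}/(4k\log d)$. The weight of a collection of groups is the product of their weights. By (15) and $\pi\ge1/d$,
$$d^{-r}\le W(e)\le1,\qquad\sum_{e\in\mathcal R:\,v\in e}W(e)\le\frac1{2k}\quad(v\in V_{t_0}).\tag{17}$$

**Lemma 14.** *There is $C_1=C_1(r)$ such that, with independent clocks, any two given nodes (possibly equal) are both read with probability at most $d^{C_1}W(\mathcal P)$. Here $\mathcal P$ is the set of groups met by their paths from the root.*

*Proof.* Take a descending path $\mathsf v_0,\dots,\mathsf v_m$. For $i\ge1$, let $G_i\ni\mathsf v_i$ be its groups, with edges $e_i$. Put $s_i=c(G_i)$ and $s_{m+1}=t_0$. Let $\underline s$ be the largest of the times $T_0,T_1,\dots$ that is at most $s$.

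If Test is called at $\mathsf v_m$, the following event $\mathcal N(\mathsf v_0,\mathsf v_m)$ occurs:

1. $s_1>\dots>s_m$.
2. For each $i$, no group $G\ne G_i$ of $\mathsf v_{i-1}$ with $c(G)<s_i$ is successful.
3. For each $i$, every $\mathsf u\in G_i-\mathsf v_i$ is free at time $\min(c(\mathsf u),\underline{s_{i+1}})$.

To see this, consider the chain of nested calls. Condition 2 holds because $G_i$ was reached. For $i<m$, the call at $\mathsf v_i$ is made in some round $i'$, and its threshold $\min(c(\mathsf v_i),T_{i'})$ exceeds $s_{i+1}$. This gives condition 1. It also gives condition 3, because $T_{i'-1}\ge\underline{s_{i+1}}$ and the group passed all earlier rounds. Every node is free at $T_0=t_0$, which covers the cases $i'=1$ and $i=m$.

Condition on the clocks in $G_1,\dots,G_m$, and assume condition 1. The events in conditions 2 and 3 depend on disjoint subtrees. By Lemma 13, their probabilities are at most $2/\phi(s_i)$ and $4/\phi(\min(c(\mathsf u),s_{i+1}))$, respectively.

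Multiply the first bound by the clock density of $\mathsf v_i$, and the second by that of $\mathsf u$. The results are at most $2/d$ and $(4/d)\phi(s_i)/\phi(s_{i+1})$. The ratios telescope, so the whole integrand is at most
$$\prod_i(4/d)^{j(e_i)}\Big(\frac{\phi(s_i)}{\phi(s_{i+1})}\Big)^k\le\phi(t_1)^k\prod_i(4/d)^{j(e_i)}.$$
The maximum of at most $k$ independent uniform variables has density at most $k$ times the uniform density. So condition 1 holds on a fraction at most $k^m/m!$ of the cube of clock values. Using $y^m/m!\le\exp(y)$, we get
$$\mathbb P(\mathcal N(\mathsf v_0,\mathsf v_m))\le\phi(t_1)^k\frac{(4^{k+1}k^2\log d)^m}{m!}\prod_iW(e_i)\le d^{O_r(1)}\prod_iW(e_i).$$

If a non-root node is read, Test is called at its parent. Let the two parents be $\mathsf u,\mathsf u'$. If they lie on one root path, or if one of the given nodes is the root, use the bound for a single path. Otherwise, let $\mathsf w$ be their last common ancestor, with children $\mathsf w_1,\mathsf w_2$ leading to them. The events $\mathcal N(\text{root},\mathsf w)$, $\mathcal N(\mathsf w_1,\mathsf u)$ and $\mathcal N(\mathsf w_2,\mathsf u')$ depend on disjoint sets of clocks, so they are independent.

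In either case at most four groups of $\mathcal P$ are omitted. By (17), restoring their weights costs a factor at most $d^{4r}$. ∎

By (17), the paths of length $m$ from a root have total weight at most $2^{-m}$. Reversing the sequence of labels and edges along a path preserves its weight. Hence
$$\mathbb E[\text{number of nodes read}]\le2d^{C_1},\qquad\sum_{v\in V_{t_0}}\mathbb P(\text{the run from }v\text{ reads label }u)\le2d^{C_1}\tag{18}$$
for every $u$.

### 6.3 Collisions

Let $U_0=U\cap V_{t_0}$.

**Lemma 15.** *W.o.p. over the first phase, the run from a uniform vertex of $U_0$, with independent clocks, reads two nodes with the same label with probability at most $d^{-3}$.*

*Proof.* A *pattern* consists of a vertex $v\in U_0$ and distinct groups $G_1,\dots,G_m$ of $\mathbb T_v$, where $m\ge0$, with the following property. Put $G_0=\{\text{root}\}$. The parent of each $G_i$ lies in some earlier $G_{i'}$, and $i'=i-1$ for all but at most one $i$.

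The groups on two root paths, listed one path after the other, form a pattern. A pattern *collides* if two of its nodes have the same label. By Lemma 14, it suffices to show that the colliding patterns have total weight at most $d^{-C_1-3}|U_0|$.

By (17), the ways to extend a pattern of length $m_0$ by $m$ groups have total additional weight at most $(1+(m_0+m)^2)2^{-m}$. So patterns longer than $\log^2N$ have total weight $N^{-\omega(1)}$. From now on we consider only patterns of length at most $\log^2N$. Let $\Xi$ be the total weight of those that collide.

Fix $Z\subseteq V$. Let $e_i$ be the edge of $G_i$, and let $u_i$ be the label of its parent. Put $Z_0=Z\cup\{v\}$ and $Z_i=Z_{i-1}\cup e_i$. Step 0 is *clean* if $v\notin Z$ and no edge inside $Z_0$ contains $v$. Step $i\ge1$ is clean if $e_i$ is clean over $(Z_{i-1},u_i)$. A pattern is *$Z$-minimal* if its last step is its only unclean step.

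Clean steps introduce only new labels. So every colliding pattern has a $Z$-minimal initial segment. On $\mathcal G$, summing over extensions gives, for every $Z$,
$$\Xi\le\log^5N\sum_{\mathcal P\ Z\text{-minimal}}W(\mathcal P).$$

Fix an integer $b$. Apply this inequality to the $b$ factors of $\Xi^b$ in turn, taking $Z$ to consist of the roots and the vertices of the edges of the earlier patterns. Always $|Z|=O(\log^2N)$.

Describe each pattern by its root, its parents and edges, and a marking of each new vertex as lying in $V_{t_0}$ or in $I_{t_0}$. Give these markings the prices $d/L$ and $t_0/L$, respectively. By Lemma 5,
$$\mathbb E[\Xi^b\mathbf 1_{\mathcal G}]\le2(\Pi\log^5N)^b.$$
Here $\Pi$ is the maximum, over marked sets $Z$, of the sum of weight times price over descriptions of $Z$-minimal patterns. We bound $\Pi$ step by step.

- Step 0 contributes at most $d|U|/L$ if it is clean. Otherwise it contributes at most $|Z|+|Z|^k\Delta_kd/L\lesssim1$.

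- An edge with $e_i\cap Z_{i-1}=\{u_i\}$ contributes, summed over its markings,
$$\frac{(\pi d/L+t_0/L)^k-(t_0/L)^k}{4k\log d}=\frac{t_1^k-t_0^k}{4kD\log d}\le\frac1{2kD}.$$
So a clean step contributes at most $1/2$, including the choice of the parent within a given group. By Lemma 6, the unclean steps of this type contribute $\lesssim D^{-\epsilon}$.

- Edges with $|e_i\cap Z_{i-1}|=j\in[2,k]$ contribute $\lesssim\Delta_j(2d/L)^{r-j}\lesssim d^kD^{-\epsilon}$.

- The case $e_i\subseteq Z_{i-1}$ cannot follow a sequence of clean steps. Take the least $i'$ with $e_i\subseteq Z_{i'}$. Since $u_i\notin Z$ and step 0 is clean, $i'\ge1$. Cleanness of step $i'$ then forces $e_i=e_{i'}$. The labels so far are distinct, so the parent of $G_i$ is either a member of $G_{i'}$ or the parent of $G_{i'}$. The first possibility is excluded by the definition of the tree, and the second would give $G_i=G_{i'}$.

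Choosing the length and the exceptional parent costs only a polylogarithmic factor. Hence
$$\Pi\lesssim\Pi_0:=1+(d|U|/L)\,d^kD^{-\epsilon}.$$
As $b$ is arbitrary, Markov's inequality gives $\Xi\le d\,\Pi_0$ w.o.p. By (14) and the choice of $\delta$, this is at most $\frac12d^{-C_1-3}|U_0|$. ∎

### 6.4 Proof of Theorem 1

Fix a first-phase history in $\mathcal G$ that satisfies Lemma 15. Let $n=\lceil d^5\rceil$ and $n'=\lceil d^{C_1+3}\rceil$. Choose $v_1,\dots,v_n\in U_0$ independently and uniformly. Put independent clocks on separate copies of the trees $\mathbb T_{v_i}$, and let $\xi_i$ indicate that the $i$th root is free at its own clock time. The $\xi_i$ are independent, with mean $(1+O^*(\eta))\pi$ by Lemma 13.

We build the true clocks from these trees. Perform the runs in order. Whenever a node is read, copy its clock to its label. If the label already has a clock, or the run has already read $n'$ nodes, declare the run *failed* instead and go to the next run. At the end, give independent clocks to all remaining open vertices.

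Condition on $v_1,\dots,v_n$. Each copied clock is fresh, and its recipient is determined by what was read earlier. So the true clocks have the correct law and are independent of $v_1,\dots,v_n$. A run that does not fail coincides with the run using the true clocks. In that case $\xi_i=\mathbf 1[v_i\in I]$.

By (18) and Lemma 15, given the earlier runs, a run fails with probability at most
$$\frac{2d^{C_1}}{n'}+\frac{2d^{C_1}nn'}{|U_0|}+d^{-3}\le d^{-2}.$$
By the Azuma–Hoeffding inequality, the following hold with probability $1-O(\exp(-d/2))$.

- At most $2nd^{-2}$ runs fail.
- The average of the $\xi_i$ is within $d^{-2}$ of their mean.
- The average of $\mathbf 1[v_i\in I]$ is within $d^{-2}$ of $|I\cap U_0|/|U_0|$. For this, condition on the true clocks.

Since $\pi\ge1/d$, we get $|I\cap U_0|=(1+O^*(\eta))\pi|U_0|$. With (14), this gives
$$|I\cap U|=(1+O^*(\eta))\frac{(t_0+\pi d)|U|}L=(1+O^*(\eta))\frac{t_1|U|}L.$$
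Finally $t_1=x+O^*(1/d)$, so Theorem 1 holds with $c=\delta/5$. ∎

## 7. Applications

**Lemma 16.** *Suppose every eigenvalue of $A$ is within $o(1)$ of a set $\Sigma\subseteq[0,1]$ of bounded size. Then (2) holds.*

*Proof.* Let $f(z)=\prod_{\sigma\in\Sigma}(z-\sigma)$ and fix $p\ge2$. Then $\|f(A)\|_{2\to2}=o(1)$ and $\|f(A)\|_{\infty\to\infty}=O(1)$, so $\|f(A)\|_{p\to p}=o(1)$.

On the boundary of the complex rectangle $[-1/p,2]\times[-1,1]$, we have $|f(z)|\ge p^{-|\Sigma|}$. Also, $f(z)-f(A)$ equals $z-A$ times a polynomial in $A$ with bounded degree and coefficients. Hence $\|(z-A)^{-1}\|_{p\to p}=O_p(1)$ on this boundary.

Cauchy's formula gives $\|\exp(-sA)\|_{p\to p}=O_p(\exp(s/p))$. So the supremum in (2) is $O_p((ND)^{1/p})$, and $p$ is arbitrary. ∎

*Proof of Corollary 2.* Here $V=\binom{[n]}j$, and the stated $D$ is the number of copies of $H$ through a given $j$-set. Condition (1) is verified in [1, Section 3]: strict balance gives the bounds on the $\Delta_i$, and minimum degree at least 2 gives $\Gamma=O(n^{v_H-j-1})$.

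By symmetry, $A$ is a convex combination of matrices $A_0,\dots,A_{j-1}$, where $A_i$ moves a $j$-set to a uniform $j$-set meeting it in exactly $i$ points. Compare $A_i$ with the walk that picks a uniform $i$-subset and then a uniform $j$-set containing it. The matrix of this walk is positive semidefinite. It differs from $A_i$ by a symmetric matrix with absolute row sums $O(1/n)$. So the eigenvalues of $A$ lie in $[-O(1/n),1]$.

The powers of $A$ lie in the $(j+1)$-dimensional space of $S_n$-invariant matrices, so $A$ has at most $j+1$ distinct eigenvalues. Lemma 16 gives (2).

Strict balance, applied to two intersecting edges, gives $(v_H-j)/(e_H-1)<j-1$. So the set $U$ of $j$-sets containing a given vertex has $|U|\ge LN^\gamma$ for some $\gamma>0$. Apply Theorem 1 and take a union bound over the $n$ vertices. ∎

*Proof of Corollary 3.* In both hypergraphs all pairs have the same codegree. So the eigenvalues of $A$ are $1$ and $-1/(N-1)$, and (2) holds.

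For progressions, $D=r(N-1)/2$ and $\Delta_2=O(1)$. Suppose that $S\cup\{v\}$ and $S\cup\{v'\}$ are progressions, and take distinct $s,s'\in S$. Then $v=s+\theta(s'-s)$ and $v'=s+\theta'(s'-s)$, with $\theta\ne\theta'$ from a set of $O(1)$ residues. These equations determine $s$ and $s'$, so $\Gamma=O(1)$.

For collinear triples in a plane, $N=q^2+q+1$, $D=(q+1)\binom q2$, $\Delta_2=q-1$ and $\Gamma=\binom{q-1}2$. Here $N^2/L^2=2q+O(1)$, and (3) gives $2x^2=3\log q+\log\log q+\log3+o(1)$.

Thus (1) holds in both cases, and Theorem 1 gives the stated sizes. ∎

## 8. Proof of Theorem 4

Notation in this section is local.

**The construction.** Let $X=\mathbb Z_{2M}$ and $Y=\mathbb Z_M$ be disjoint, and let $\rho=M^{-1/100}$. The group $\mathbb Z_{2M}$ acts by translation on the triples with two vertices in $X$ and one in $Y$. Include each orbit independently with probability $1-\exp(-\rho)$. Every vertex then has degree $|\mathcal H|/M$, so $\mathcal H$ is regular.

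An orbit has at most two triples through any vertex. Distinct triples sharing two vertices lie in different orbits. Indeed, a translation between them would fix the $Y$-vertex or preserve the $X$-pair, so it would be translation by $M$. That translation sends a triple to itself or to a triple sharing only its $Y$-vertex.

By the bounded differences inequality, with high probability $D\sim2\rho M^2$, $\Delta_2=O(\rho M)$ and $\Gamma=O(\rho^2M^2)$. Then (1) holds with $\epsilon=10^{-3}$, and $N(\log N/D)^{1/2}=O(\sqrt{\rho^{-1}\log M})$. It suffices to show that $|I|\ge1/\rho$ with probability bounded away from zero, jointly over $\mathcal H$ and the process. Averaging then gives a fixed hypergraph as required.

**A Markov chain.** Run the process by offering independent uniform vertices. With probability $1-O(\rho^{-42}/M)$, the first $\lceil\rho^{-7}\rceil$ offers are distinct and their triples lie in distinct orbits.

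Let $a$ and $b$ count the accepted vertices in $X$ and $Y$. During these offers, up to an error $o(1)$ in total variation, $(a,b)$ is a Markov chain. Each offer increases $a$ with probability $\frac23\exp(-\rho ab)$ and increases $b$ with probability $\frac13\exp(-\rho\binom a2)$.

Put $n=\lceil\rho^{-1/2}\rceil$ and $a_*=\lceil\sqrt{8\rho^{-1}\log(1/\rho)}\rceil$. While $a\le a_*$, each offer increases $b$ with probability at least $\rho^5$. So with high probability the chain reaches $a>a_*$ or $b\ge1/\rho$ within $\rho^{-7}$ offers. We show that the second alternative comes first with probability bounded away from zero.

**Growth of the imbalance.** Let $z=b-a/2$. The odds that the next accepted vertex lies in $Y$ rather than $X$ are at least $\frac12\exp(\rho az)\ge\frac12(1+\rho az)$. For a large constant $K$, define
$$f(a)=-\sqrt n\quad(a<n),\qquad f(a)=K\sqrt n\exp(\rho a^2/8)\quad(n\le a\le a_*).$$
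Let $G_i$ be independent geometric variables on $\{0,1,\dots\}$ with means $\frac12(1+\rho if(i))$, and put $S_a=\sum_{i<a}(G_i-\frac12)$.

If $z\ge f(i)$ when $a$ reaches $i$, the number of acceptances in $Y$ before the next one in $X$ stochastically dominates $G_i$. Since $f(a_*)\ge1/\rho$, it is enough to bound from below the probability that $S_a\ge f(a)$ for all $a\le a_*$.

The first $n$ increments of $S$ have means $O(n^{-1/2})$, variances tending to $3/4$, and bounded third moments. By the invariance principle, with probability at least some $c(K)>0$ we have $\min_{a\le n}S_a\ge-\sqrt n$ and $S_n\ge2f(n)$.

For $i\ge n$ we have $f(i+1)-f(i)=(\frac14+o(1))\rho if(i)$. Hence $\mathbb E(S_a-S_n)\ge\frac32(f(a)-f(n))$ for $n\le a\le a_*$. By the Hájek–Rényi maximal inequality, the probability that some $S_a-S_n$ differs from its mean by at least $f(a)/2$ is at most
$$4\sum_{i=n}^{a_*-1}\frac{\operatorname{Var}G_i}{f(i)^2}=O(K^{-2}+\rho^2a_*^3)\le\frac12.$$
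This event is independent of the first $n$ increments. So with probability at least $c(K)/2$, we have $S_a\ge f(a)$ for all $a\le a_*$. ∎
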